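# A many-body mobility edge in a translation-invariant chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theory of local integrals of motion assumes that the whole many-body spectrum is localized. We extend it to partly localized spectra and prove that these occur in a clean nearest-neighbor chain. The model is kinetically constrained. At large chemical potential, and for almost all values of its other couplings, it has a sharp edge at a finite energy density. Above the edge, weak eigenstate thermalization holds in every eigenbasis and no local integral of motion exists. Below it, every site carries an exponentially localized integral of motion and charge transport is absent. The localization length diverges with exponent exactly 2, and no finite-range chain can have a smaller exponent. In a variant with arbitrarily fast decaying interactions, the localized phase also has a complete set of integrals of motion and area-law eigenstates.

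## I. Introduction

An isolated quantum system may act as its own heat bath, or it may keep a local memory of its initial state. In the first case one expects the eigenstate thermalization hypothesis (ETH) to hold. The best understood example of the second is many-body localization (MBL), which is explained by a complete set of local integrals of motion (LIOMs) [2]. This theory, reviewed by Abanin and Papić [1], concerns fully localized spectra. So do the mathematical constructions of LIOMs [3].

The original prediction was richer. A *many-body mobility edge* should separate localized states at low energy density from thermal states at high energy density [4]. Numerical studies support this picture [5]. However, De Roeck, Huveneers, Müller and Schiulaz argued that mobile hot bubbles destroy such an edge in every short-range system [6].

Several constructions bear on this question. Huang obtains an edge from an assumed disorder-driven transition [7]. Yin, Nandkishore and Lucas prove low-energy localization in models without geometric locality [8]. The closest result is due to Tu, Li and Das Sarma [9], whose nearest-neighbor chain has a finite-temperature transition between phases that obey and violate weak ETH. It requires an infinite hierarchy of mirror-symmetric couplings, each chosen sufficiently small. Its authors explain that it escapes the bubble argument because it has no well-defined bubbles.

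A separate line of work found freezing transitions in kinetically constrained chains [10,11]. The analytic results there concern the connectivity of configuration space, which does not imply quantum thermalization. Translation invariance does imply a form of thermalization when the spectrum is nondegenerate [12,13]. In a constrained chain this condition is the difficult point, since it fails throughout the frozen phase.

Here we prove both sides of such a transition, with no assumption on the spectrum, in a translation-invariant chain with finitely many couplings. Section II introduces the model and states the results. The main step is in Section III, where we show that the spectrum is nondegenerate on the thermal side. Eigenstate thermalization follows in Section IV. Sections V–VII treat the integrals of motion, transport and entanglement below the edge. Section VIII gives a general bound on the localization length, which our model saturates. In Section IX we discuss what remains unproved.

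## II. A constrained chain and its phase diagram

Consider a ring of $L$ sites. Throughout, $L\ge5$ is prime and $L\to\infty$ along the primes. Each site carries a *letter* $\eta_x\in\{a,b,0,w\}$, with charge $s_x=1,1,0,-1$ respectively. We call $a,b$ carriers and $w$ a wall. Each site also carries three fermion modes, collected in a column $c_x$. The Hamiltonian is

$$
H=\mu S+H_0+V,\qquad S=\sum_x s_x, \tag{1}
$$

$$
H_0=\sum_x\Big[u_{\eta_x}+c_x^\dagger\varepsilon c_x+\big(c_{x+1}^\dagger M_{\eta_x}c_x+\text{h.c.}\big)\Big],
$$

$$
V=\sum_x\Big[g_1|b\rangle\langle a|_x+g_2|0b\rangle\langle a0|_{x,x+1}+g_3|00\rangle\langle aw|_{x,x+1}+\text{h.c.}\Big].
$$

Here $u_\alpha$ is real, $g_i$ is complex, $\varepsilon$ is a Hermitian $3\times3$ matrix, and the $M_\alpha$ are complex $3\times 3$ matrices. We collect these couplings in a real vector $\gamma$. The charge $S$ and the fermion number $N_f$ are conserved.

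Walls do not hop, and a wall can be removed only by a carrier on its left. This is a version of the particle-conserving East constraint [11].

The Jordan–Wigner image of one bond term, summed over translations, defines a nearest-neighbor spin ring with 32 states per site. At fixed $N_f$ this ring is equivalent to (1), possibly with every $M_\alpha$ reversed in sign. We use the spin language for local observables and the fermion language for the spectrum.

Let $\rho$ be the Gibbs state at inverse temperature $\beta$, let $p_n$ be its weight on the eigenstate $|n\rangle$, and set $\|A\|_\beta^2=\operatorname{tr}(\rho A^\dagger A)$. The infinite-volume Gibbs state is $\omega_\beta$. The charge and energy of an interval $I$ are $S_I$ and $H_I$.

When only part of the spectrum is localized, the tails of a LIOM must be measured at the relevant energy density. A *LIOM at $\beta$ with length $\xi\ge1$* is a sequence of Hermitian operators $\tau$, one for each $L$, such that

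$$
[H,\tau]=0,\qquad \liminf_{L\to\infty}\operatorname{Var}_\beta\tau>0,\qquad \|\tau-\tau^{(r)}\|_\beta^2\le Ce^{-r/\xi}. \tag{2}
$$

The approximants $\tau^{(r)}$ have norm at most 1 and act on nested intervals of $r$ sites containing the origin. We take $\tau^{(L)}=\tau$, and $C$ is independent of $L$. The localization length $\xi(\beta)$ is the infimum of the possible $\xi$, and is infinite if there is no LIOM.

**Theorem 1.** For every sufficiently large $\mu$ and almost every $\gamma$ with $|\gamma|\le1$, there is a $\beta_c=\ln2/(2\mu)+O(\mu^{-2})$ with the following properties.

(a) Let $0\le\beta<\beta_c$. For every local $A$ with $\omega_\beta(A)=0$ and every choice of eigenbases,

$$
\lim_{L\to\infty}\sum_np_n\max_m|\langle m|A|n\rangle|^2=0. \tag{3}
$$

There is no LIOM at $\beta$.

(b) Let $\beta>\beta_c$. There are commuting projectors $\tau_x$, one for each site, which are LIOMs at $\beta$. Moreover, $\|S_I(t)-S_I\|_\beta$ is bounded uniformly in $I$, $t$ and $L$.

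(c) As $\beta\downarrow\beta_c$, the product $\xi(\beta)(\beta-\beta_c)^2$ stays between two positive constants.

The Gibbs weights concentrate at an energy density $e(\beta)$, which is strictly decreasing in $\beta$. The edge $e(\beta_c)$ therefore lies strictly between the ground-state and infinite-temperature energy densities.

We use three known facts about equilibrium in one dimension. Their constants are uniform on bounded ranges of $\beta$.

**(E1)** For translation-invariant interactions, the ring Gibbs states converge to a unique state $\omega_\beta$, whose connected correlations vanish at large distance. The pressure is differentiable, and its derivatives give the thermal densities. For finite range it is analytic in all couplings [14].

**(E2)** Let $\rho_I$ and $\rho_{I^c}$ be the Gibbs states of an open interval and of its complement. Then

$$
C^{-1}\rho_I\otimes\rho_{I^c}\le\rho\le C\rho_I\otimes\rho_{I^c}. \tag{4}
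$$

The interval may be the whole ring, cut open. This follows from Araki's bound $\|e^{-sH}Ae^{sH}\|\le C^{|J|}\|A\|$ for $A$ supported on an interval $J$ of an open chain [14,15]. Inserted in the Dyson series, it bounds $e^{-\beta H/2}e^{\beta(H_I+H_{I^c})/2}$ and its inverse, which gives (4).

**(E3)** For bounded finite-range interactions, $\operatorname{Var}_{\rho_I}H_I\le K|I|$. This follows by summing the clustering bound of Ref. [16].

Facts (E2) and (E3) do not require translation invariance. Facts (E1) and (E2) also hold for interactions that decay faster than any exponential [14,15], apart from analyticity, which we do not need in that case.

We define $\beta_c$ as the zero of the charge density $\sigma(\beta)=\omega_\beta(s_x)$. To see that it is unique, introduce the pressure

$$
\Phi(\theta,\gamma)=\lim_{L\to\infty}L^{-1}\ln\operatorname{tr}e^{\theta S-H_0-V},\qquad \sigma(\beta)=\partial_\theta\Phi(-\beta\mu,\beta\gamma).
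$$

We have $\Phi(\theta,0)=\ln[8(2e^\theta+1+e^{-\theta})]$. Put $v=\beta\mu$. On $0\le v\le2$, analyticity shows that $\sigma$ is within $O(1/\mu)$, in the $C^1$ norm, of

$$
\frac{2e^{-v}-e^{v}}{2e^{-v}+1+e^{v}}.
$$

This function has negative derivative and vanishes at $v=\frac12\ln2$. Hence $\sigma$ has exactly one zero in this range, and the zero is simple.

For $v\ge2$ we use $|\Phi(\theta,\beta\gamma)-\Phi(\theta,0)|\le Cv/\mu$ and $\Phi(-v,0)-\Phi(0,0)\ge v-\ln 4\ge v/4$. For large $\mu$ they give $\Phi(-v,\beta\gamma)>\Phi(0,\beta\gamma)$, so $\sigma<0$ by convexity.

Thus $\sigma<0$ for all $\beta>\beta_c$. For $0\le\beta<\beta_c$ we have $0<\sigma<1$, and the fermion density is $3/2+O(1/\mu)$.

## III. From frozen configurations to a nondegenerate spectrum

Call a sector $(S,N_f)$ *regular* if $0<S<L$ and $L$ does not divide $N_f$.

**Proposition 1.** For almost every $\gamma$ and every prime $L\ge 5$, each eigenvalue belonging to a regular sector is a simple eigenvalue of $H$.

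As in other two-species models [17], the fermions see the letters as a potential. We first show that at $V=0$ their energy identifies the letter configuration up to translation. We then show that $V$ removes the remaining degeneracy.

Fix a regular sector and drop the constant $\mu S$. The sector contains no constant letter configuration. Since $L$ is prime, each configuration has $L$ distinct translates, and we call its translation class a *necklace*. Let $m(\eta)\in\mathbb Z^4$ count the occurrences of each letter. Its entries are smaller than $L$ and have no common divisor.

Treat the entries of the $M_\alpha$ as independent variables, and set $M_\eta=M_{\eta_L}\cdots M_{\eta_1}$. We use three fermion modes because different cyclic words can have identical traces in dimension two [18]. The following auxiliary fact is what we need in dimension three.

**Lemma 1.** The characteristic polynomial of $M_\eta$ is irreducible and determines the necklace of $\eta$.

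*Proof.* Set all $M_\alpha=M$. The roots become the $L$th powers of the eigenvalues of a generic matrix. They are distinct and are permuted transitively by monodromy, which proves irreducibility.

The determinant $\prod_\alpha(\det M_\alpha)^{m_\alpha}$ determines $m$. Let $G=\mathbb Z^4/\mathbb Zm\cong\mathbb Z^3$, let $y_x\in G$ be the letter count of $\eta_1\dots\eta_{x-1}$, and let $Y=\{y_1,\dots,y_L\}$. The coordinate sum modulo $L$ orders $Y$ cyclically. The differences $y_{x+1}-y_x$ identify the letters, because the four unit vectors are distinct in $G$. It therefore suffices to recover $Y$ up to translation.

Choose three characters $\varphi_1,\varphi_2,\varphi_3$ of $G$. Let $D_\alpha$ be the diagonal matrix of their values on the unit vector $\alpha$. Put $M_\alpha=D_\alpha(1+tB)$, where $B_{12}=B_{23}=B_{31}=1$ and the other entries vanish. With $f(\varphi)=\sum_{y\in Y}\varphi(y)$,

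$$
(M_\eta-1)_{ij}=tB_{ij}f(\varphi_j/\varphi_i)+O(t^2).
$$

The coefficient of $t^3$ in $\det(M_\eta-1)$ is thus $f(\varphi)f(\psi)f(\varphi^{-1}\psi^{-1})$, for arbitrary characters $\varphi,\psi$. Its Fourier coefficients are the triple correlations

$$
N(p,q)=\#\{y\in Y:\ y+p\in Y,\ y+q\in Y\}.
$$

Order $G$ lexicographically. The largest $p$ with $N(p,0)>0$ is $\max Y-\min Y$, and it arises only from $y=\min Y$. For this $p$, the set of $q$ with $N(p,q)>0$ is $Y-\min Y$. ∎

**Lemma 2.** Let $\lambda_j(\eta)$, $j=1,2,3$, be the eigenvalues of $M_\eta$. The algebraic functions $\lambda_j(\eta)^{1/L}$, taken over all $j$ and all necklaces, are linearly independent over $\mathbb C$.

*Proof.* Let $\mathbb K$ be the field generated over $\mathbb C(M)$ by all the $\lambda_j(\eta)$. By Kummer theory, $L$th roots of elements of $\mathbb K$ are linearly independent if no ratio of two of the elements is an $L$th power in $\mathbb K$. Suppose that $\lambda/\lambda'$ is such a power.

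The eigenvalues lie in the integral closure $\mathcal R$ of $\mathbb C[M]$ in $\mathbb K$. They can vanish only above the irreducible hypersurfaces $\det M_\alpha=0$. At a generic point of such a hypersurface each $M_\eta$ has three distinct eigenvalues, as diagonal matrices show. The extension is therefore unramified there. At most one eigenvalue of $M_\eta$ vanishes, and it does so to order $m_\alpha<L$.

Along every prime divisor of $\mathcal R$, the orders of $\lambda$ and $\lambda'$ thus lie in $\{0,\dots,L-1\}$. They agree modulo $L$, so they are equal. Since $\mathcal R$ is normal, $\lambda/\lambda'\in\mathcal R$.

The coefficients of the minimal polynomial of $\lambda/\lambda'$ are then polynomials in the $M_\alpha$. They are invariant under a common rescaling of these matrices, so they are constants, and $\lambda/\lambda'$ is constant. Letting every $M_\alpha$ tend to the identity gives $\lambda=\lambda'$. By Lemma 1, the two are the same root for the same necklace. ∎

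Let $F_\eta$ be the fermion Hamiltonian with $N_f$ particles in the background $\eta$. At $V=0$, the levels in each momentum sector are $u\cdot m(\eta)+e$. Here $\eta$ runs over necklaces and $e$ over eigenvalues of $F_\eta$.

**Lemma 3.** For almost all fermion couplings:

(i) the eigenvalues $e$, taken over all necklaces, are distinct;

(ii) eigenvalues of three different necklaces never obey $e_C=(1-r)e_A+re_B$ with rational $r$.

In addition:

(iii) $\det(E-F_\eta)$ is irreducible as a polynomial in $E$ and the couplings.

*Proof.* Each coincidence in (i) or (ii) is the vanishing of a polynomial in the couplings. It suffices to show that this polynomial is nonzero for complex couplings. We may therefore treat the backward hopping matrices as independent variables, set them to zero, and let $\varepsilon$ be arbitrary. Write $\zeta=e^{2\pi i/L}$.

For $\varepsilon=0$, the single-particle energies are $\zeta^k\lambda_j^{1/L}$. If $K_j\subset\mathbb Z_L$ lists the occupied values of $k$, then

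$$
e=\sum_{j=1}^3\Sigma(K_j)\,\lambda_j(\eta)^{1/L},\qquad \Sigma(K)=\sum_{k\in K}\zeta^k.
$$

For prime $L$, the only rational relation among the $\zeta^k$ is that their sum vanishes. Thus $\Sigma(K)=0$ only if $K$ is empty or full. Since $L\nmid N_f$, some $\Sigma(K_j)$ is nonzero. Lemma 2 now gives (ii), and it gives (i) for different necklaces.

For a single necklace, take every $M_\alpha=\operatorname{diag}(d_1,d_2,d_3)$ and take $\varepsilon$ diagonal. Then $e=\sum_j[\varepsilon_j|K_j|+d_j\Sigma(K_j)]$. The pair $(|K|,\Sigma(K))$ determines $K$, which completes (i).

For (iii), start from this point with $\varepsilon=0$ and distinct nonzero $|d_j|$. Label the orbitals by $(j,k)$, and consider two kinds of loops.

- Rotate the phase of $(M_\alpha)_{jj}$ by $2\pi$, for a letter $\alpha$ occurring in $\eta$. This shifts $k$ by $m_\alpha$ in flavor $j$ alone, and so generates all cyclic shifts of that flavor.
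- Set $\varepsilon_{12}=1$ and $\varepsilon_{21}=z$. The orbitals $(1,k)$ and $(2,k)$ have a square-root branch point at $z=-(d_1-d_2)^2\zeta^{2k}/4$. These points differ for different $k$, so a loop exchanges just one pair. The same holds for flavors 2 and 3.

These permutations generate the symmetric group on the $3L$ orbitals. It acts transitively on the $N_f$-particle levels, which are distinct by (i). This proves (iii). ∎

*Proof of Proposition 1.* We first note that the moves in $V$ connect all letter configurations of the sector. If there is a wall, then $S>0$ implies that some carrier is followed by a possibly empty string of zeros and then a wall. The carrier can hop to that wall and remove it. Repeating this removes all walls. Configurations without walls are connected by hopping and by $a\leftrightarrow b$.

Let $\chi_k(E,\gamma)$ be the characteristic polynomial at momentum $k$. We claim that it is irreducible. Suppose that $\chi_k=R_1R_2$, with both factors monic and of positive degree in $E$. At $V=0$, Lemma 3 assigns all levels of each necklace to one factor. By connectivity, some move joins a necklace $\eta$ of $R_1$ to a necklace $\eta'$ of $R_2$.

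Let $T$ translate the letters and $T_f$ the fermions. The block of $V$ between the two necklaces is

$$
\sum_{l=0}^{L-1}\langle T^l\eta'|V|\eta\rangle\,e^{ikl}\,T_f^{-l}.
$$

At most one move connects two given configurations, so some coefficient is nonzero when all $g_i\ne0$. The powers of $T_f$ are linearly independent, because $L\nmid N_f$ forces each occupation pattern to have $L$ distinct translates. Hence the block is nonzero. Fix Hermitian fermion couplings obeying Lemma 3, and choose levels $A$ of $\eta$ and $B$ of $\eta'$ with $V_{AB}\ne0$.

Every move changes the number of letters $a$. Therefore $V_{AA}=V_{BB}=0$, and $E_A=E_B$ defines a hyperplane in $u$. A third level $C$ can coincide with these two on the whole hyperplane only if

$$
E_C-E_A=r(E_B-E_A)
$$

identically in $u$. Comparing letter counts shows that $r$ is rational. The cases $r=0,1$ contradict (i). Otherwise the three letter counts differ, which contradicts (ii). So there is a point $u^*$ where $A$ and $B$ cross and no other level has their energy.

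At $(u,V)=(u^*,0)$, this energy is a simple root of $R_1$ and a simple root of $R_2$. The two nearby eigenvalues are therefore real-analytic functions of the couplings. Now move $u$ so that $E_A-E_B=\delta$, and turn on $tV$. Degenerate perturbation theory gives the splitting

$$
\sqrt{\delta^2+4t^2|V_{AB}|^2}+O(\delta^2+t^2). \tag{5}
$$

This cannot be the absolute value of a real differentiable function of $(\delta,t)$, because the linear part of such a function vanishes on a line. Hence $\chi_k$ is irreducible.

Next we show that the $\chi_k$ are different. Take letter-independent fermion couplings with distinct single-particle energies, and take all $g_i<0$. Letters and fermions then decouple. By connectivity and the Perron–Frobenius theorem, the sector has a unique ground state. Conjugate $H$ by $\exp(2\pi ij\sum_xxs_x/L)$, with $j$ an integer. This changes only the phases of $g_2$ and $g_3$, and shifts the ground-state momentum by $\pm2\pi jS/L$. Since $S$ is invertible modulo $L$, every momentum contains the unique ground state for some couplings. Thus $\chi_k\neq\chi_{k'}$ for $k\ne k'$.

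The product $\prod_k\chi_k$ therefore has no repeated factor, and its discriminant is a nonzero polynomial in $\gamma$. Coincidences between different sectors also occur only on a null set, since $u$ and $\varepsilon$ contain chemical potentials for $S$ and $N_f$. A countable union over $L$ and the sectors completes the proof. ∎

## IV. Eigenstate thermalization above the edge

We now prove Theorem 1(a). The passage from translation invariance to weak ETH follows the idea of Refs. [12,13].

Let $0\le\beta<\beta_c$, and let $B_x$ denote the translates of a local operator $B$. By (E1),

$$
\lim_{\ell\to\infty}\lim_{L\to\infty}\Big\|\frac1\ell\sum_{x=1}^{\ell}B_x-\omega_\beta(B)\Big\|_\beta=0. \tag{6}
$$

Averaging over translations shows that $S/L$ and $N_f/L$ concentrate at their thermal values, which lie in $(0,1)$ and $(1,2)$. Let $\mathcal G$ be the set of eigenstates in a small fixed window around these densities. Its Gibbs weight tends to one.

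A local operator changes $S$ and $N_f$ by bounded amounts. For large $L$ it therefore connects $\mathcal G$ only to regular sectors. By Proposition 1, all eigenstates in those sectors are nondegenerate and have definite momentum.

For $n\in\mathcal G$, the value $\langle n|B_x|n\rangle$ is independent of $x$. Equation (6) then gives

$$
\sum_np_n\big|\langle n|B|n\rangle-\omega_\beta(B)\big|^2\to0. \tag{7}
$$

Similarly, $\langle m|A|n\rangle=\langle m|\ell^{-1}\sum_{x=1}^\ell e^{iqx}A_x|n\rangle$, where $q$ is the momentum difference. It follows that

$$
\max_m|\langle m|A|n\rangle|^2\le\frac1{\ell^2}\sum_{x,y=1}^{\ell}\big|\langle n|A_x^\dagger A_y|n\rangle\big|.
$$

By (7), the Gibbs average of the right side tends to $\ell^{-2}\sum_{x,y}|\omega_\beta(A_x^\dagger A_y)|$. If $\omega_\beta(A)=0$, this vanishes as $\ell\to\infty$. This proves (3). In particular, typical eigenstates have the thermal reduced density matrix, and hence the thermal entanglement entropy, on every fixed interval.

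Local memory is lost as well. Decompose $A(t)=\sum_\nu e^{i\nu t}A_\nu$ into frequency components, which are orthogonal for $\|\cdot\|_\beta$. For $n\in\mathcal G$, at most one eigenstate contributes to $A_\nu|n\rangle$. Thus (3) gives $\max_\nu\|A_\nu\|_\beta\to0$. For any $B$ with $\|B\|\le1$, local or not, the infinite-time average obeys

$$
\overline{\big|\operatorname{tr}[\rho B^\dagger A(t)]\big|^2}\le\sum_\nu\|B_\nu\|_\beta^2\|A_\nu\|_\beta^2\le\max_\nu\|A_\nu\|_\beta^2\to0. \tag{8}
$$

Suppose now that $\tau$ were a LIOM. With $B=\tau$, the correlation in (8) is independent of time. The convergence is uniform over bounded $A$ on a fixed interval, so $\operatorname{Cov}_\beta(\tau,\tau^{(r)})\to0$ for each $r$. Then (2) gives $\limsup_L\operatorname{Var}_\beta\tau\le Ce^{-r/2\xi}$ for every $r$, which is a contradiction. Theorem 1(a) is proved.

## V. Below the edge: local integrals of motion

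Let $\beta>\beta_c$, so that $\sigma<0$. The conserved quantities come from the random-walk criterion for freezing used in Refs. [10,11]. They are localized in a statistical sense, as in Ref. [19].

Call a site $x$ *blocked* if every interval ending at $x$, of length $1,\dots,L$, has negative charge. Let $\tau_x$ be the corresponding projector.

Blocked sites stay blocked. Such a site is a wall, so no move acts on the bond $(x,x+1)$. A move on another bond $(y-1,y)$ affects only one of the defining intervals, namely $[y,x]$. It can raise the charge of that interval, by one, only if $y-1$ holds a carrier. In that case $[y-1,x]$ has negative charge, so $[y,x]$ had charge at most $-2$ and remains negative. Since all moves are reversible, $[H,\tau_x]=0$.

Extend the configuration periodically, and define a walk by $W(x)-W(x-1)=s_x$. If $S<0$, the blocked sites are those where $W$ reaches a new minimum. Downward steps have size one, so the ring has exactly $-S$ blocked sites. If $S\ge0$ it has none. Hence $\operatorname{tr}(\rho\tau_x)\to|\sigma|$. Applying (4) to a single site shows that $|\sigma|<1$, so the variance of $\tau_x$ stays positive.

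To control the tails, let $\Pr$ denote the Gibbs distribution of the letters, and put $\phi(\theta)=\Phi(\theta-\beta\mu,\beta\gamma)$. Cutting a bond changes the logarithm of a partition function by a bounded amount. Therefore $\ln\operatorname{tr}e^{\theta S_I-\beta H_I}=|I|\phi(\theta)+O(1)$. Since $S_I$ commutes with $H_I$, Eq. (4) and the exponential Markov inequality give

$$
\Pr(S_I\ge0)\le Ce^{-\Gamma|I|},\qquad \Gamma=\max_{\theta\ge0}\,[\phi(0)-\phi(\theta)]. \tag{9}
$$

Here $\Gamma>0$ because $\phi'(0)=\sigma<0$. In the same way,

$$
\Pr(S_I\ge\sigma|I|/2)\le Ce^{-c|I|}. \tag{10}
$$

Define $\tau_x^{(r)}$ by testing only the intervals of length at most $r$. Summing (9) over the longer intervals gives

$$
\|\tau_x-\tau_x^{(r)}\|_\beta^2\le Ce^{-\Gamma r}. \tag{11}
$$

Thus $\tau_x$ is a LIOM. In an eigenbasis that diagonalizes the $\tau_x$, the local observable $\tau_x^{(r)}$ violates (7) for large $r$.

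Blocked sites are also closely spaced. Suppose that $S<0$ and that the $r$ sites ending at $x$ are unblocked. The minimum of $W$ on $(-\infty,x]$ is then attained at some $y$ with $x-L<y\le x-r$, and the interval $(y,x]$ has nonnegative charge. Summing (9), with the whole ring included to cover $S\ge 0$, we find

$$
\Pr(r\text{ given consecutive sites are unblocked})\le Ce^{-\Gamma r}. \tag{12}
$$

The charge between two blocked sites is conserved. On each joint eigenspace of the $\tau_x$, therefore,

$$
\|S_I(t)-S_I\|\le C(1+D_1+D_2),
$$

where $D_1,D_2$ are the distances from the ends of $I$ to the nearest blocked sites. We set $D_i=L$ if there are none. By (12), these distances have bounded second moments. This completes the proof of Theorem 1(b).

## VI. Dynamics below the edge and Griffiths effects

Fermions can tunnel through blocked sites and carry energy. Rare frozen patterns, however, act as bottlenecks, much as rare regions do in disordered chains [20]. We assume the generic condition that $\varepsilon$ has no eigenvalue in common with the dimer matrix $\begin{pmatrix}\varepsilon&M_0^\dagger\\M_0&\varepsilon\end{pmatrix}$.

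**Proposition 2.** Fix $\mu$, $\varepsilon$ and $M_0$, and let $\alpha>0$ and $\beta_1<\infty$. If $\|M_w\|$ is sufficiently small, then for each $\beta_c<\beta\le\beta_1$,

$$
\|H_I(t)-H_I\|_\beta\le C(1+|t|)^\alpha
$$

uniformly in $I$ and $L$.

Diffusion would give growth as $t^{1/4}$, so energy transport can be made arbitrarily subdiffusive.

*Proof.* A *barrier* is an occurrence of the word $w^n(0w)^n$ whose first site is blocked. All its walls are then blocked, and all its letters are frozen. The positions of barriers are functions of the $\tau_x$.

Let $h$ be the single-particle matrix on a barrier. At $M_w=0$ it consists of $n$ copies of $\varepsilon$ followed by $n$ dimers. For small $M_w$, let $Q$ be the spectral projector of $h$ onto the eigenvalues near those of $\varepsilon$.

Write $hQ$ and $h(1-Q)$ as contour integrals, and expand the resolvent in $M_w$. A term that starts at the first site and contains fewer than $n$ factors $M_w$ does not reach a dimer. It therefore does not contribute to $h(1-Q)$. The same argument applies to $hQ$ at the last site. With $\kappa=C\|M_w\|$,

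$$
\|h(1-Q)\mathbf 1_{\rm first}\|+\|hQ\,\mathbf 1_{\rm last}\|\le C\kappa^n.
$$

Assign the energy $c^\dagger hQc$ to the left of the barrier and $c^\dagger h(1-Q)c$ to its right. These two operators commute, and the rest of the chain couples only to the end sites. The energy between two disjoint barriers thus changes at a rate at most $C\kappa^n$.

For each end of $I$, let $D_i$ now be the distance one must go to the right to pass a complete barrier, capped at $L$. On each joint eigenspace of the $\tau_x$,

$$
\|H_I(t)-H_I\|\le C(D_1+D_2+|t|\kappa^n). \tag{13}
$$

If $I$ or its complement contains no barrier, (13) follows from the trivial bound by its length.

To estimate $D_i$, place the end of $I$ at the origin and take $2r+3n\le L$. Call $x\in(0,r]$ a *candidate* if $W(x)<W(y)$ for all $-r\le y<x$. The number of candidates is at least $\min_{-r\le y\le0}W(y)-W(r)$. By (9) and (10), except with probability $Ce^{-cr}$, there are at least $|\sigma|r/2$ candidates and all of them are blocked.

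Reveal the letters from left to right. At a candidate, test whether the next $3n-1$ letters complete the barrier word, and then continue to the next candidate. By (4), each test succeeds with conditional probability at least $q^n$, where $q>0$ depends only on $\mu$ and $\beta_1$. Hence

$$
\Pr(D_i>r+3n)\le Ce^{-cr}+\exp\!\big(-q^n|\sigma|r/6n\big).
$$

Together with $D_i\le L$, this gives $\|D_i\|_\beta\le Cnq^{-n}$. Choose $n=\lceil\ln(2+|t|)/\ln(1/\kappa)\rceil$ in (13). The claim follows once $\ln(1/q)/\ln(1/\kappa)<\alpha$. ∎

## VII. Entanglement and a complete set of integrals of motion

The fermions were needed only to distinguish necklaces. Rapidly decaying interactions can do this without coupling the two sides of a blocked site. The low-temperature phase is then fully localized.

Call a word $y$ *admissible* if all its initial segments have nonnegative charge. Let $\Pi_x^y$ project onto an occurrence of $y$ starting at $x$. Remove the fermions, and consider

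$$
H'=\mu S+\sum_xu_{\eta_x}+V+\sum_x\ \sum_{y\ \text{admissible},\ |y|\le L}J_y\Pi_x^y. \tag{14}
$$

The $J_y$ are independent and uniform in $[-\delta_{|y|},\delta_{|y|}]$, where $0<\delta_n\le e^{-n^2}$ is any prescribed sequence. Every realization is translation invariant. Let $\sigma(\beta)$ now denote its charge density.

**Theorem 2.** For almost all $u$, $g$ and $J$, the following holds at every $\beta\ge0$.

(a) If $\sigma(\beta)>0$, the conclusions of Theorem 1(a) hold for $H'$.

(b) If $\sigma(\beta)<0$, commuting LIOMs uniquely label an eigenbasis of a subspace whose Gibbs weight is $1-O(e^{-cL})$. The Gibbs-averaged entanglement entropy of an interval in these eigenstates is bounded uniformly in its length and in $L$. The norm $\|H'_I(t)-H'_I\|_\beta$ is bounded uniformly in $I$, $t$ and $L$.

Both cases occur. For bounded $u$ and $g$, the pressure differs by $O(\beta)$ from that of the on-site term $\mu S$. By convexity, $\sigma$ passes from positive to negative within a window around $\beta\mu=\frac12\ln2$, which shrinks as $\mu\to\infty$.

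*Proof.* A necklace with $S>0$ has an admissible rotation, obtained by starting just after a minimum of its walk over one period. The $J_y$ with $|y|=L$ therefore shift the necklace energies independently. At $V=0$ the levels are distinct linear functions of the couplings, and any two can cross without a third. The proof of Proposition 1 now applies to every sector with $0<S<L$. Since $\sigma<1$ by (4), Section IV gives (a).

For (b), the estimates of Section V apply unchanged. No site inside an occurrence of an admissible word is blocked. On a joint eigenspace of the $\tau_x$ with $S<0$, the operator $H'$ is therefore a constant plus a sum of Hamiltonians on the segments between consecutive blocked sites.

Each segment independently holds an admissible word of total charge zero. The joint eigenspace is thus a tensor product over the segments. Choose an eigenbasis for each segment length. Products of these vectors are eigenstates of $H'$.

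Let $\tau_x^{n,j}$ project onto the states in which $x$ is blocked and the next segment has length $n$ and is in state $j$. It equals $\tau_x$ times a projector on the following $n+1$ sites, so it inherits the exponential tail (11). These operators commute with each other and with $H'$. They uniquely label the chosen eigenstates with $S<0$, and by (9) the other states have exponentially small weight.

Only the two segments cut by the ends of $I$ contribute to its entanglement or to a change in its energy. Both quantities are bounded by a constant times the lengths of those segments. Equation (12) completes the proof. ∎

## VIII. Localization length at the transition

We finally show that LIOMs cannot disappear while their length is still finite. The argument is a change of measure, in the spirit of the Harris–Chayes bounds [21]. Thermal energy fluctuations play the role of the disorder.

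**Theorem 3.** Consider any sequence of rings with fixed local dimension and uniformly bounded finite-range interactions, disordered or not. Then $\xi(\beta)^{-1/2}$ is Lipschitz on every bounded interval of $\beta$. In particular, $\xi(\beta)\ge c|\beta-\beta_c|^{-2}$ near any point $\beta_c$ at which LIOMs cease to exist.

*Proof.* Enlarge the interval of $\beta$ by one on each side. Take $K\ge2$ in (E3) for this larger interval, and put $k=\sqrt{K/2}$.

Let $X$ act on an interval $I$ of $r$ sites, with $\|X\|\le2$. We claim that for $0<k|\delta|<z\le1$,

$$
\|X\|_\beta^2\le Ce^{-z^2r}\quad\Longrightarrow\quad\|X\|_{\beta+\delta}^2\le C'e^{-(z-k|\delta|)^2r}. \tag{15}
$$

By (4) we may use the open-interval Gibbs states, which commute with each other. Both squared norms are then classical averages of $\langle n|X^\dagger X|n\rangle\in[0,4]$ over the eigenstates of $H_I$. Let $\Lambda$ be the ratio of the weights at $\beta+\delta$ and at $\beta$, and let $Z_I$ be the partition function. For $q=z/(k|\delta|)>1$, fact (E3) gives

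$$
\ln\mathbb E_\beta\Lambda^q=\ln Z_I(\beta+q\delta)-q\ln Z_I(\beta+\delta)+(q-1)\ln Z_I(\beta)\le q(q-1)k^2\delta^2r.
$$

Here $q|\delta|\le1$, so all the inverse temperatures lie in the enlarged interval. Hölder's inequality now bounds $\|X\|_{\beta+\delta}^2$ by a constant times

$$
\exp\!\big[-(1-1/q)z^2r+(q-1)k^2\delta^2r\big]=e^{-(z-k|\delta|)^2r}.
$$

This proves (15).

Let $\tau$ be a LIOM at $\beta$ with length $z^{-2}$, and suppose that $2k|\delta|<z$. Apply (15) to the differences $\tau^{(r+1)}-\tau^{(r)}$ and sum. At $\beta+\delta$, the tail bound in (2) then holds with length $(z-k|\delta|)^{-2}$.

The variance also stays positive. Suppose instead that it tends to zero along a subsequence, and let $\bar\tau$ be the mean at $\beta+\delta$. For fixed $r$ and large $L$ in the subsequence,

$$
\|\tau^{(r)}-\bar\tau\|_{\beta+\delta}^2\le Ce^{-(z-k|\delta|)^2r}.
$$

Applying (15) in the reverse direction gives $\liminf_L\operatorname{Var}_\beta\tau\le Ce^{-(z-2k|\delta|)^2r}$ for every $r$. This contradicts (2).

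We have shown that

$$
\xi(\beta+\delta)^{-1/2}\ge\xi(\beta)^{-1/2}-k|\delta|
$$

whenever $2k|\delta|<\xi(\beta)^{-1/2}$. Iterating in small steps extends this to all $\delta$ within the chosen interval for which the right side is positive. Otherwise the inequality is trivial. Exchanging the two temperatures completes the proof. ∎

For the model (1), $\xi$ is infinite when $0\le\beta<\beta_c$, so Theorem 3 gives the lower bound in Theorem 1(c). For the upper bound, $\phi''$ is bounded near the edge, so (9) gives $\Gamma\ge c\sigma^2$. The zero of $\sigma$ is simple, and (11) yields

$$
\xi(\beta)\le\max(1,\Gamma^{-1})\le C(\beta-\beta_c)^{-2}.
$$

This completes the proof of Theorem 1. The exponent 2 is known for classical lengths at freezing transitions [10,11]. Here it applies to the best localized of all conserved quantum operators.

## IX. Outlook and some open questions

A homogeneous nearest-neighbor chain can thus pass from an insulator with LIOMs to eigenstate thermalization at a sharp energy density, while its free energy stays analytic. Hot bubbles occur with positive density in the insulator. They cannot travel, because the blocked sites around them are conserved. The mobility of bubbles used in Ref. [6] is therefore an additional hypothesis, which does not follow from locality and weak ETH at high energy.

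The results have three limitations. First, the thermal phase is established in the sense of (3) and (8): for typical eigenstates, on rings of prime length, and with the long-time limit taken first. We have no bound on the thermalization time and no proof of a nonzero conductivity above the edge.

Second, the area law and the completeness of the LIOMs are proved for (14), but not for (1). Setting $M_w=0$ in (1) decouples the chain at every blocked site, but our proof of nondegeneracy does not cover that case. Extending it would give full localization and ETH in one nearest-neighbor model.

Third, the couplings are generic only within the constrained family. A term that lets walls hop destroys the conservation of the $\tau_x$. Whether an unconstrained chain, such as the random-field XXZ model, has a mobility edge remains open. If exponentially localized LIOMs survive up to such an edge and vanish beyond it, Theorem 3 forces their length to diverge with exponent at least 2.

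## References

[1] D. A. Abanin and Z. Papić, *Recent progress in many-body localization*, arXiv:1705.09103.

[2] M. Serbyn, Z. Papić and D. A. Abanin, Phys. Rev. Lett. **111**, 127201 (2013); D. A. Huse, R. Nandkishore and V. Oganesyan, Phys. Rev. B **90**, 174202 (2014).

[3] J. Z. Imbrie, J. Stat. Phys. **163**, 998 (2016); D. S. Borgnia et al., arXiv:2612.43760.

[4] D. M. Basko, I. L. Aleiner and B. L. Altshuler, Ann. Phys. **321**, 1126 (2006); I. V. Gornyi, A. D. Mirlin and D. G. Polyakov, Phys. Rev. Lett. **95**, 206603 (2005).

[5] D. J. Luitz, N. Laflorencie and F. Alet, Phys. Rev. B **91**, 081103 (2015); P. Brighi, D. A. Abanin and M. Serbyn, arXiv:2005.02999.

[6] W. De Roeck, F. Huveneers, M. Müller and M. Schiulaz, Phys. Rev. B **93**, 014203 (2016).

[7] Y. Huang, arXiv:1507.01304.

[8] C. Yin, R. Nandkishore and A. Lucas, Phys. Rev. Lett. **133**, 137101 (2024).

[9] Y.-T. Tu, Z.-J. Li and S. Das Sarma, arXiv:2608.00157.

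[10] A. Morningstar, V. Khemani and D. A. Huse, Phys. Rev. B **101**, 214205 (2020); C. Pozderac et al., Phys. Rev. B **107**, 045137 (2023).

[11] P. Brighi, M. Ljubotina and M. Serbyn, arXiv:2210.15607; C. Wang and Z.-C. Yang, Phys. Rev. B **108**, 144308 (2023).

[12] G. Biroli, C. Kollath and A. M. Läuchli, Phys. Rev. Lett. **105**, 250401 (2010); J. P. Keating, N. Linden and H. J. Wells, Commun. Math. Phys. **338**, 81 (2015).

[13] Y. Huang and A. W. Harrow, arXiv:1907.13392; S. Pilatowsky-Cameo and S. Choi, arXiv:2409.07516.

[14] H. Araki, Commun. Math. Phys. **14**, 120 (1969); **44**, 1 (1975).

[15] D. Pérez-García and A. Pérez-Hernández, arXiv:2004.10516, Section 2.

[16] Y. Kimura and T. Kuwahara, arXiv:2403.11431; see also T. Bergamaschi and C.-F. Chen, arXiv:2510.08533.

[17] M. Schiulaz and M. Müller, AIP Conf. Proc. **1610**, 11 (2014).

[18] R. D. Horowitz, Commun. Pure Appl. Math. **25**, 635 (1972); S. Lawton, L. Louder and D. B. McReynolds, arXiv:1312.1261.

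[19] T. Rakovszky, P. Sala, R. Verresen, M. Knap and F. Pollmann, Phys. Rev. B **101**, 125126 (2020).

[20] K. Agarwal et al., Phys. Rev. Lett. **114**, 160401 (2015); W. De Roeck, L. Giacomin, F. Huveneers and O. Prosniak, arXiv:2408.04338.

[21] J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, Phys. Rev. Lett. **57**, 2999 (1986); A. Chandran, C. R. Laumann and V. Oganesyan, arXiv:1509.04285.
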